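\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}

\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\F{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cC{{\mathcal C}}
\def\cR{{\mathcal R}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\rr{{\mathfrak r}}
\def\hX{{\widehat X}}
\def\hV{{\widehat V}}
\def\hZ{{\widehat Z}}
\def\hS{{\widehat S}}
\def\Id{{\mathrm{Id}}}
\DeclareMathOperator{\curl}{curl}
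\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\title[From rigid Brownian spheres to a fluid-kinetic equation]{A derivation of the Navier--Stokes--Vlasov--Fokker--Planck system from rigid Brownian spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$ rigid spheres, with radius and mass of order $1/n$, which move in a three-dimensional Navier--Stokes fluid and feel independent white noise forces. For independent initial states and a well-prepared fluid, we prove that every weak solution converges at rate $n^{-1/2}$ to the solution of the Navier--Stokes--Vlasov--Fokker--Planck system, as long as the limiting fluid velocity is $C^1$. The no-slip condition is not regularized, the data need not be small or monokinetic, and no separation of the spheres is assumed along the motion. The proof adapts a change of measure from the theory of closed-loop mean field games, in which each particle carries its own Girsanov density as a weight.
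\end{abstract}

\maketitle

\section{Introduction}

Let $n$ identical rigid balls be immersed in a viscous incompressible fluid on the torus $\TT=\R^3/\mathbb Z^3$. The fluid has unit density and viscosity. Each ball has radius $a=1/(6\pi n)$, and its mass $m$ exceeds that of the displaced fluid by $1/n$. The fluid velocity $u^n$ and the centers $X^i$, velocities $V^i$ and angular velocities $\omega^i$ of the balls obey
\begin{equation}\label{eq:micro}
\begin{aligned}
&\partial_tu^n+u^n\cdot\nabla u^n-\Delta u^n+\nabla p^n=0,\quad \dv u^n=0 &&\text{outside the balls},\\
&u^n=V^i+\omega^i\times(x-X^i) &&\text{on } B(X^i,a),\\
&dX^i_t=V^i_t\,dt,\qquad m\,dV^i_t=\mathsf F^i_t\,dt+\tfrac{\sigma}{n}\,dW^i_t.
\end{aligned}
\end{equation}
Here $\mathsf F^i$ is the integral of the fluid stress over the surface of ball $i$, and $\omega^i$ is driven by the corresponding torque. The $W^i$ are independent Brownian motions, and $\sigma>0$.

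By Stokes' law, one expects $n\mathsf F^i$ to be close to $u(t,X^i)-V^i$, where $u$ is a macroscopic velocity. This leads to the Navier--Stokes--Vlasov--Fokker--Planck system, a standard model of sprays and aerosols:
\begin{equation}\label{eq:macro}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\dv_v\big((u-v)f\big)=\tfrac{\sigma^2}{2}\Delta_vf,\\
&\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\int_{\R^3}(v-u)f\,dv,\qquad \dv u=0 .
\end{aligned}
\end{equation}

\subsection{The derivation problem}
It is a long-standing problem to obtain \eqref{eq:macro} from \eqref{eq:micro}, with or without noise. The static half of the question is well understood. For particles with prescribed positions and velocities, the drag term arises by homogenization \cite{Allaire,DGR,CH}, and the rate and the fluctuations are known for random configurations \cite{HJ}. These theorems assume that the configuration is well distributed. The difficulty is to show that the dynamics keep it so.

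The closest dynamical results known to us are of two kinds. For a quasi-static Stokes fluid without noise, H\"ofer and Schubert \cite{HS} treat particles of vanishing inertia, and H\"ofer, Mecherbet and Schubert \cite{HMS} derive the Vlasov--Stokes system for monokinetic data and short times. In both regimes nearby particles have nearly the same velocity, and they stay apart. With noise and general velocities, Flandoli, Leocata and Ricci \cite{FLR} derive \eqref{eq:macro} in two dimensions from a model in which a mollified drag law is postulated in place of the boundary condition. We also mention the formal derivation from a two-species Boltzmann equation \cite{BDGR}, and results on rigid bodies so few or so small that they disappear in the limit \cite{FRZ}.

Mean field limits with singular \emph{pair} forces have advanced rapidly, through duality methods \cite{BDJ,DJ,NN} and, in the presence of noise, for Coulomb and Riesz forces \cite{FW,JW}. These works do not cover \eqref{eq:micro}. The force $\mathsf F^i$ is not a sum of pair terms. It depends on the past through a weak solution of the Navier--Stokes equations, which is not known to be unique, so there is no Liouville equation to work with. Moreover, since $n^2a^2$ is of order one, some balls are on a collision course with probability bounded away from zero, and Stokes' law fails for them.

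\subsection{Summary of main results}
Theorem \ref{th:main} shows that \eqref{eq:micro} converges to \eqref{eq:macro} on any time interval on which $u$ is $C^1$. The error in the fluid velocity and the root mean square error in the trajectories are both of order $n^{-1/2}$. Close encounters are allowed, and their number is shown to be bounded in probability. The theorem applies to a wide class of weak solutions, which does not specify what happens at contact. Proposition \ref{pr:existence} shows that such solutions exist globally in time. To our knowledge, this is the first derivation of a fluid-kinetic equation from rigid bodies with a general velocity distribution, and the first in which the limiting Navier--Stokes fluid feels the drag of freely moving bodies. The case $\sigma=0$ is not covered.

The main tool comes from game theory. Lacker and Le Flem \cite{LL}, building on \cite{Lacker}, study a player who deviates while all the others react through arbitrary feedback controls. They attach to each player the Girsanov density of that player's deviation. The empirical measure weighted by these densities then solves, in the limit, a linear equation in which the feedback no longer appears. Here the fluid takes the place of the other players. Girsanov transforms on finitely many particles were also used for singular pair interactions in \cite{JTT,Tom}.

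\subsection{Outline of the paper}
Section \ref{se:results} contains the definitions, the theorem and an overview of its proof. Section \ref{se:estimates} collects facts about independent particles and Stokes flows. Section \ref{se:proof} proves the theorem, apart from a statement on repeated encounters which occupies Section \ref{se:repeat}. Appendix \ref{ap:existence} constructs weak solutions.

\section{Main results}\label{se:results}

\subsection{Notation}
We write $|x-y|$ for the distance on $\TT$, $B(x,r)$ for the closed ball, $\fint$ for an average, and $\|\cdot\|_p$ for the norm of $L^p(\TT)$. Integrals without a domain are over $\TT$. A point of phase space is $z=(x,v)$, and $Z^i=(X^i,V^i)$. The dependence of the particles on $n$ is not displayed.

\subsection{Main assumptions}
Fix $T>0$ and $\sigma>0$. The first assumption concerns the limit.

\begin{assumption}\label{as:A}
The probability density $f_0$ on $\TT\times\R^3$ satisfies $f_0(x,v)\le c_1e^{-|v|^2/c_1}$ for some $c_1>0$. The field $u$ belongs to $C^1([0,T]\times\TT;\R^3)$, and $f_t$ is the law at time $t$ of
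\begin{equation}\label{eq:limitSDE}
d\overline X_t=\overline V_t\,dt,\qquad d\overline V_t=\big(u(t,\overline X_t)-\overline V_t\big)dt+\sigma dW_t,\qquad \overline Z_0\sim f_0 .
\end{equation}
The second line of \eqref{eq:macro} holds in the sense of distributions.
\end{assumption}

The first line of \eqref{eq:macro} is the forward equation of \eqref{eq:limitSDE}. For smooth data close to equilibrium, such solutions exist for every $T$; see \cite{GHMZ}. We set $u_0=u(0,\cdot)$ and
\[
\beta(t,z)=v-u(t,x),\qquad F(t,x)=\int_{\R^3}\beta(t,x,v)f_t(x,v)\,dv .
\]

\begin{assumption}\label{as:B}
For each $n$, a filtered probability space satisfying the usual conditions carries a $3n$-dimensional Brownian motion $(W^1,\dots,W^n)$ and independent $\F_0$-measurable states $Z^i_0$ with law $f_0$. There is $\Omega_n\in\F_0$ with $\PP(\Omega_n)\to1$ on which the balls are disjoint. On $\Omega_n$ we are given $\F_0$-measurable $\omega^i_0\in\R^3$ and a divergence-free $u^n_0\in L^2(\TT)$ satisfying the second line of \eqref{eq:micro}, and
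\[
\sup_n\E[\cI_n1_{\Omega_n}]<\infty,\qquad\text{where}\quad \cI_n:=n\|u^n_0-u_0\|_2^2+a^2\sum_i|\omega_0^i|^2 .
\]
\end{assumption}

For example, let $\Omega_n$ be the event that all centers are more than $4a$ apart, and take $\omega^i_0=0$ and $u^n_0=u_0+\sum_i\cT_{X^i_0,a}(V^i_0-u_0)$, with the cutoff $\cT$ of \eqref{eq:cutoff} below.

\subsection{The $n$-particle system}
Given the paths $X^i$, a \emph{test field} on a time interval is a divergence-free field $\varphi$, Lipschitz in $(t,x)$, such that for some $a'>a$ and every $i$ it equals a vector $\varphi^i(t)$ on $B(X^i_t,a')$. We write
\[
\pair{u^n}{\varphi}=\int u^n\cdot\varphi+\frac1n\sum_iV^i\cdot\varphi^i,\qquad \pair{\varphi}{\varphi}=\|\varphi\|_2^2+\frac1n\sum_i|\varphi^i|^2 .
\]
The kinetic energy is $\mathcal K=\frac12\|u^n\|_2^2+\frac1{2n}\sum_i(|V^i|^2+\frac25a^2|\omega^i|^2)$.

\begin{definition}\label{def:weak}
A \emph{weak solution} consists of progressively measurable $u^n$, $(X^i,V^i,\omega^i)_{i\le n}$, a symmetric matrix field $\cR$ and a scalar field $\rr$, together with a continuous local martingale $M$ with $M_0=0$, such that the following hold almost surely on $\Omega_n$.
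\begin{enumerate}[(1)]
\item The fields $u^n,\rr$ lie in $L^2(0,T;H^1(\TT))$, with $\dv u^n=0$ and $|\cR|\le\rr^2$. The second line of \eqref{eq:micro} holds for a.e.\ $t$, and $X^i_t=X^i_0+\int_0^tV^i_sds$.
\item For every test field, $\pair{u^n}{\varphi}$ agrees a.e.\ with a continuous function satisfying
\begin{equation}\label{eq:momentum}
d\pair{u^n}{\varphi}=\int\Big(u^n\cdot\partial_t\varphi+(u^n\otimes u^n+\cR-\nabla u^n):\nabla\varphi\Big)dx\,dt+\frac1n\sum_i\big(V^i\cdot d\varphi^i+\sigma\varphi^i\cdot dW^i\big).
\end{equation}
If the interval contains $0$, the value there is given by the initial data. The last integral is defined pathwise, by parts.
\item For a.e.\ $t$,
\begin{equation}\label{eq:energy}
\mathcal K_t+\tfrac12\|\rr_t\|_2^2\le\overline{\mathcal K}_t:=\mathcal K_0+\tfrac32\sigma^2t+M_t-\int_0^t\big(\|\nabla u^n\|_2^2+\|\nabla\rr\|_2^2\big)ds .
\end{equation}
\end{enumerate}
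\end{definition}

Solutions of Leray type, such as those of \cite{Feireisl} in the deterministic setting, correspond to $\cR=0$ and $\rr=0$. They also satisfy a balance of angular momentum, which we never use. Allowing a Reynolds stress $\cR$ enlarges the class to which the theorem applies and makes existence easy to prove.

\begin{proposition}\label{pr:existence}
For each $n$ and any law of initial data as in Assumption \ref{as:B}, a weak solution on $[0,T]$ exists on some filtered probability space.
\end{proposition}

\subsection{The convergence theorem}
Let $\overline Z^i$ solve \eqref{eq:limitSDE} with initial state $Z^i_0$ and noise $W^i$. These processes are independent, with marginals $f_t$.

\begin{theorem}\label{th:main}
Suppose Assumptions \ref{as:A} and \ref{as:B} hold, and choose any weak solution for each $n$. Then the random variables
\begin{equation}\label{eq:main}
n\,\esssup_{t\le T}\|u^n_t-u_t\|_2^2+\sum_{i=1}^n\esssup_{t\le T}|Z^i_t-\overline Z^i_t|^2 ,
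\end{equation}
set equal to zero outside $\Omega_n$, are bounded in probability as $n\to\infty$. So is the number of balls which come within distance $a$ of another ball during $[0,T]$.
\end{theorem}

In particular, for bounded Lipschitz $\varphi$, the difference $\frac1n\sum_i\varphi(Z^i_t)-\int\varphi f_t\,dz$ is of order $n^{-1/2}$ in $L^2(0,T)$, in probability.

\subsection{Ideas of the proof of the main result}
We give each ball a \emph{shadow} $\hZ^i$, which feels the same noise and the viscous drag, but not the forces between two balls near contact. The shadow solves \eqref{eq:limitSDE} with an extra drift $D^i$. We know nothing about how $D^i$ depends on the other particles, only that it is bounded in terms of the error in the fluid velocity.

Let $\zeta^i$ be the Girsanov density which removes $D^i$ and leaves the other particles to react as they will. As in \cite{LL}, the measure $\frac1n\sum_i\zeta^i_t\delta_{\hZ^i_t}$ follows the linear Fokker--Planck equation up to an average of orthogonal terms. It is therefore within $O(n^{-1/2})$ of $f_t$. Removing the weights costs an amount linear in $h=\sum_i\int|D^i|^2dt$. Products of two weights similarly bound the number and the energy of close encounters. These two quantities are the sources in a relative energy inequality for the fluid, which in turn controls $h$.

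Two points need care. First, an encounter releases its energy instantly, so the loop from energy to $h$ to encounters needs a small constant. We obtain one by measuring the drag on a shell of radius $Ka$, with $K$ large. Second, the outcome of an encounter is unknown, and it could aim a ball at a third one. Section \ref{se:repeat} shows that the noise makes it miss.

\section{Estimates}\label{se:estimates}

Two large parameters $K\ge2$ and $L\ge1$ will be used. Constants denoted $C_0$ do not depend on $n,K,L$. Constants denoted $C$ may depend on $K$, but not on $n$ or $L$. We write $x\lesssim y$ if $x\le C'(\log n)^{C'}y$ for a deterministic $C'$ which may depend on $K$ and $L$. All statements are for $n$ large given $K$ and $L$, and $o(1)$ refers to $n\to\infty$.

\subsection{Independent particles}

\begin{lemma}\label{le:density}
Let $\overline\Theta=1+\sup_{t\le T}|\overline V_t|$. There is $c>0$ such that $\E[e^{3c\overline\Theta^2}g(\overline X_t)]\le C_0\|g\|_1$ for all $t\le T$ and $g\ge0$.
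\end{lemma}
\begin{proof}
Let $R=1+\sup_{t\le T}|W_t|$. Then $|\overline V_t-e^{-t}\overline V_0|\le C_0R$, so $\overline\Theta\le|\overline V_0|+C_0R$. Given $W$, the map $\overline Z_0\mapsto\overline Z_t$ is a diffeomorphism with Jacobian $e^{-3t}$. For small $c$, changing variables bounds the conditional expectation given $W$ by
\[
C_0e^{C_0cR^2}\|g\|_1\int_{\R^3}e^{-(|v|-C_0R)_+^2/(2c_1)}dv\le C_0R^3e^{C_0cR^2}\|g\|_1 .
\]
This is integrable when $c$ is small.
\end{proof}

In particular, all velocity moments of $f_t$ are bounded in $(t,x)$.

For $n$ continuous paths $(x^i,v^i)$, put $\Theta^i_t=1+\sup_{s\le t}|v^i_s|$ and $q^i_t=\max_{j\ne i}a/(a+|x^i_t-x^j_t|)$. Let $r_0=n^{-1/3}\log n$. We call the paths \emph{regular up to time $t$} if, for all $s\le t$:
\begin{enumerate}
\item[(R1)] $\sum_i\Theta^i_s1_{B(x,r_0)}(x^i_s)<C_*nr_0^3$ for every $x\in\TT$;
\item[(R2)] no ball of radius $n^{-2/3}$ contains three of the points $x^i_s$;
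\item[(R3)] $\int_0^s\sum_i(q^i_r)^4dr<n^{-1/2}$.
\end{enumerate}

\begin{lemma}\label{le:regular}
For a suitable constant $C_*$, with probability tending to one, $n$ independent copies of $\overline Z$ are regular up to time $T$ and satisfy $\max_i\Theta^i_T\le\log n$.
\end{lemma}
\begin{proof}
The speed bound follows from Lemma \ref{le:density}. For fixed $(s,x)$, the same lemma gives $\E\exp(\sum_i\Theta^i_T1_{B(x,2r_0)}(x^i_s))\le\exp(C_0nr_0^3)$. Since $nr_0^3=\log^3n$, a union bound over a grid of mesh $1/n$ yields (R1). Using a time grid of mesh $n^{-2/3}/\log n$, we see that (R2) fails, under the speed bound, with probability at most $C_0n^3\cdot n^{-4}\cdot n^{2/3}\log n$. Finally, $\E\sum_i(q^i_s)^4\le C_0n^2a^3$, which gives (R3).
\end{proof}

Summing (R1) over dyadic shells shows that, for $p\in\{1,2\}$, $x\in\TT$ and any set $A$ of indices,
\begin{equation}\label{eq:potential}
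\frac1n\sum_{i\in A}\frac{\Theta^i}{(a+|x-x^i|)^p}\le C_0+\frac{C_0\log^3n}{n\,(a+\min_{i\in A}|x-x^i|)^p}.
\end{equation}
Note also that (R1) implies $\Theta^i\lesssim1$.

\subsection{Stokes flows}
Let $\varsigma$ be the uniform probability measure on $\partial B(0,a)$. The flow of a ball translating with velocity $e$ in $\R^3$ is
\[
\Gamma_0(y)e=\curl\big(\gamma(|y|)\,e\times y\big),\qquad \gamma(r)=\tfrac12\ \ (r\le a),\qquad \gamma(r)=\tfrac{3a}{4r}-\tfrac{a^3}{4r^3}\ \ (r\ge a).
\]
The matrix $\Gamma_0$ is Lipschitz and equals $\Id$ on $B(0,a)$. With $\pi_e=\frac{3a}{2}|y|^{-3}(e\cdot y)1_{\{|y|>a\}}$, Stokes' law reads
\begin{equation}\label{eq:stokes}
-\Delta(\Gamma_0e)+\nabla\pi_e=6\pi a\,e\,\varsigma=\tfrac1ne\,\varsigma .
\end{equation}
Let $\Gamma$ be the periodic, mean zero, divergence-free solution of $-\Delta\Gamma+\nabla\Pi=(\varsigma-1)\Id$. The periodic and whole-space Stokeslets differ by a smooth function near the origin. Hence $\Gamma-n\Gamma_0$ is bounded in $C^1(B(0,1/4))$ uniformly in $n$, and
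\begin{equation}\label{eq:Gamma}
|\Gamma(y)|\le C_0(a+|y|)^{-1},\qquad|\nabla\Gamma(y)|\le C_0(a+|y|)^{-2}.
\end{equation}

Fix a smooth radial $\chi$, equal to $1$ for $|y|\le3/2$ and supported in $\{|y|<2\}$. As in homogenization theory \cite{Allaire,DGR}, we measure the drag with a truncated flow,
\[
\Lambda(y)e=\curl\big(\chi(y/(Ka))\,\gamma(|y|)\,e\times y\big).
\]

\begin{lemma}\label{le:drag}
There is a matrix field $\eta$, supported in $\{3Ka/2\le|y|\le2Ka\}$, with $|\eta|\le C_0(Ka)^{-3}$, such that for every divergence-free $\phi\in H^1(B(0,2Ka))$,
\[
n\int\nabla\phi:\nabla(\Lambda e)=e\cdot\Big(\int\phi\,d\varsigma-\int\eta^\top\phi\Big).
\]
Moreover, $\int\eta=\Id$ and $\int\eta^\top\Gamma_0=0$.
\end{lemma}
\begin{proof}
Define $\eta$ by $-\Delta(\Lambda e)+\nabla(\chi(\cdot/(Ka))\pi_e)=\frac1n(e\varsigma-\eta e)$. Its support and size follow from \eqref{eq:stokes} and the explicit formulas, and testing with $\phi$ gives the identity. Constant $\phi$ gives $\int\eta=\Id$. For $\phi=\Gamma_0b$, the left side equals $e\cdot b$ by \eqref{eq:stokes}, which gives the last claim.
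\end{proof}

For a Lipschitz divergence-free field $g$ on $B(x,2r)$, define
\begin{equation}\label{eq:cutoff}
(\cT_{x,r}g)(x+y)=\curl\Big(\chi(y/r)\int_0^1s\,g(x+sy)\times y\,ds\Big).
\end{equation}
The integral is a vector potential of $g$. Thus $\cT_{x,r}g$ is divergence-free, equals $g$ on $B(x,3r/2)$, and vanishes outside $B(x,2r)$. With suprema over $B(x,2r)$,
\begin{equation}\label{eq:cutoffbound}
\sup|\cT_{x,r}g|\le C_0\sup|g|,\qquad r\sup|\nabla\cT_{x,r}g|\le C_0\sup(|g|+r|\nabla g|).
\end{equation}
For two balls $i<j$ we compose cutoffs of different radii, a device taken from \cite{FRZ}:
\[
\cC^{ij}=(1-\cT_{X^j,a})(1-\cT_{X^i,4a}).
\]
Whatever the distance between the balls, $\cC^{ij}g$ vanishes on $B(X^i,3a/2)\cup B(X^j,3a/2)$. Indeed, if $B(X^j,2a)$ meets $B(X^i,3a/2)$, then it lies in $B(X^i,6a)$, where $(1-\cT_{X^i,4a})g$ is already zero. Also $\cC^{ij}g=g$ at distance more than $8a$ from both centers.

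\begin{remark}\label{re:test}
Some of our test fields have the form $\Gamma_0(\cdot-X^i)b+b'$ near an isolated ball, and are constant on that ball only. They may still be used in \eqref{eq:momentum}. To see this, add $[\Lambda((\cdot-X^i)/\lambda)-\Lambda(\cdot-X^i)]b$ and let $\lambda\downarrow1$. The added field and its first derivatives tend to zero boundedly and almost everywhere.
\end{remark}

\section{Proof of the main limit theorem}\label{se:proof}

\subsection{Shadows and the comparison field}
Set $\rho=n^{-0.51}$ and $\rho_1=n^{-0.99}$. Let $\Omega'\in\F_0$ be the part of $\Omega_n$ on which $\cI_n<L$, all initial centers are more than $\rho_1$ apart, and (R1), (R2) hold at time $0$. Then $\PP(\Omega')\ge1-C_0/L-o(1)$. The following construction takes place on $\Omega'$. On its complement we set $\tau=0$ and $J=h=\cH=0$.

Let $\tau_i$ be the first time that $X^i$ is within $10Ka$ of another center. Call that particle the \emph{partner} of $i$, breaking ties by index. Particle $i$ is \emph{free} before $\tau_i$ and \emph{marked} from then on. A marked particle is \emph{bound} until its distance from its partner reaches $\rho$, and \emph{released} afterwards. Let $I=I_t$ be the set of free particles.

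Let $\tau^{\rm rep}$ be the first time that a marked particle is within $\rho_1$ of another particle, not counting its partner while the two are bound. Before $\tau^{\rm rep}$, the marked particles form disjoint pairs, whose members were marked at the same time.

For a matrix field $\Psi$, define the vector $\mathcal A[\Psi]$ by $\mathcal A[\Psi]\cdot e=-n\int\nabla u^n:\nabla(\Psi e)$. Put $A^i=\mathcal A[\Lambda(\cdot-X^i)]$ if $i$ is free or released. For a bound pair, put $A^i=A^j=\frac12\mathcal A[\Psi^{ij}]$, where $\Psi^{ij}e=e-\cC^{ij}e$. The \emph{shadow} of particle $i$ is
\[
d\hX^i_t=\hV^i_t\,dt,\qquad d\hV^i_t=A^i_t\,dt+\sigma dW^i_t,\qquad\hZ^i_0=Z^i_0 .
\]
From now on, $\Theta^i$ and $q^i$ refer to the shadows. Let $b^i=\beta(t,\hZ^i)$ and $D^i=A^i+b^i$, so that $\hZ^i$ solves \eqref{eq:limitSDE} with the extra drift $D^i$. Define
\[
h_t=\int_0^t\sum_{i=1}^n|D^i|^2ds,\qquad h^\circ_t=\int_0^t\sum_{i\in I}|D^i|^2ds,\qquad J_t=\sum_{i:\,\tau_i\le t}(\Theta^i_{\tau_i})^2 .
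\]
The number of marked particles is at most $J$. Let $\tau_*=\tau^{\rm rep}\wedge\inf\{t:J_t\ge L\}$.

Let $\Phi$ consist of the five functions $\beta$, $v_k\beta$ for $k=1,2,3$, and $\beta'=-\beta-\partial_tu-v\cdot\nabla u$. For $\phi\in\Phi$, set
\[
S[\phi](x)=\frac1n\sum_{j\in I}\Gamma(x-X^j)\phi(t,\hZ^j)-\int_{\TT\times\R^3}\Gamma(x-x')\phi(t,z')f_t(z')\,dz' .
\]
Write $S=S[\beta]$. Near a free particle, define the mismatch $m^i$ by
\begin{equation}\label{eq:mismatch}
u+S=u(t,\hX^i)+\Gamma_0(\cdot-X^i)b^i+m^i .
\end{equation}
For $t<\tau_*$, the \emph{comparison field} is
\[
U=u+S+\Xi,\qquad \Xi=-\sum_{i\in I}\cT_{X^i,a}m^i-\sum_{\text{marked pairs}}(1-\cC^{ij})(u+S).
\]
It equals $U^i=\hV^i$ on a free ball and $U^i=0$ near a marked ball. The terms of $\Xi$ are supported in disjoint sets, whose union $\cN$ has volume at most $C_0n^{-2}$. Put $w=u^n-U$ and $w^i=V^i-U^i$. The average of $w$ over the surface of ball $i$ is $w^i$. Define
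\[
\cH_t=n\Big(\overline{\mathcal K}_t-\pair{u^n}{U}_t+\tfrac12\pair UU_t+\tfrac12\int_0^t\big(\|\nabla w\|_2^2+\|\nabla\rr\|_2^2\big)ds\Big).
\]
This process is right-continuous and jumps only when a pair is marked. At $\tau_*$ we define it by its left limit. By \eqref{eq:energy}, for a.e.\ $t$,
\begin{equation}\label{eq:majorant}
2\cH_t\ge n\big(\|w_t\|_2^2+\|\rr_t\|_2^2\big)+\sum_{i=1}^n|w^i_t|^2+n\int_0^t\big(\|\nabla w\|_2^2+\|\nabla\rr\|_2^2\big)ds .
\end{equation}
With only the last term on the right, this holds for every $t$.

Finally, let $\tau$ be the minimum of $T$, $\tau_*$, the first time that $\cH\vee h\ge L$, and the first time that the shadows fail to be regular. We stop $J,h,h^\circ,\cH$ at $\tau$. After $\tau$ we set $D^i=0$ and continue the shadows by \eqref{eq:limitSDE}. Thus the shadows are defined on all of $[0,T]$, and $h_T\le L$.

For $\phi\in\Phi$, let $k_\phi(x,z')$ be $\Gamma(x-x')\phi(t,z')$ minus its mean under $f_t(z')dz'$. Set
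\[
\hS[\phi](x)=\frac1n\sum_{j=1}^nk_\phi(x,\hZ^j_t),\qquad \hS^i=\frac1n\sum_{j\ne i}k_\beta(\hX^i_t,\hZ^j_t).
\]
The fluctuations of the shadows are measured by
\[
\cS_t=n\Big|\frac1n\sum_{j=1}^nb^j-\int F\Big|^2+n\sum_{\phi\in\Phi}\|\hS[\phi]\|_2^2+\sum_{i=1}^n|\hS^i|^2 .
\]

\subsection{Reduction to four estimates}
Let $y(t)=\E[\cH_t+J_t+h_t]$ and $Y(t)=1+\int_0^ty(s)\,ds$.

\begin{proposition}\label{pr:fluct}
For all $t\le T$, we have $\E\cS_t\le C_0(1+\E h_t)$. Moreover, the shadows are regular up to time $T$ with probability $1-o(1)$.
\end{proposition}

\begin{proposition}\label{pr:energy}
The function $y$ is bounded, and for all $t\le T$,
\begin{align}
\E h^\circ_t&\le C_0K^{-1}\E\cH_t+CY(t),\label{eq:E1}\\
\E h_t+\E\sum_{i:\,\tau_i\le t\wedge\tau}(\Theta^i_{t\wedge\tau})^2&\le\E h^\circ_t+C\,\E[\cH_t+J_t],\label{eq:E2}\\
\E\cH_t&\le\E J_t+CY(t).\label{eq:E3}
\end{align}
\end{proposition}

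\begin{proposition}\label{pr:encounters}
For all $t\le T$, we have $\E J_t\le C_0\E h^\circ_t+\frac14\E\cH_t+CY(t)$.
\end{proposition}

\begin{proposition}\label{pr:repeat}
We have $\PP(\Omega'\cap\{\tau=\tau^{\rm rep}\})\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $C_0$ does not depend on $K$, we can fix $K$ so large that \eqref{eq:E1} and Proposition \ref{pr:encounters} give $\E J_t\le\frac12\E\cH_t+CY(t)$. Then \eqref{eq:E1}--\eqref{eq:E3} give $y\le CY$. By Gronwall's inequality, $y(T)\le C$, with $C$ independent of $L$. Markov's inequality and Propositions \ref{pr:fluct} and \ref{pr:repeat} yield
\[
\limsup_{n\to\infty}\PP(\tau<T)\le C/L .
\]
It therefore suffices to prove the claims on $\{\tau=T\}$, for fixed $L$. There, the number of balls having a close encounter is at most $J_T$.

Since $u$ is Lipschitz, $\sum_i\sup_t|\hZ^i_t-\overline Z^i_t|^2\le C_0h_T$. Lemma \ref{le:path}(b) below gives $|Z^i-\hZ^i|\lesssim1/n$ while $i$ is free. For marked particles, $|V^i|^2\le2L$ by \eqref{eq:majorant}, and $\hV^i$ is controlled by \eqref{eq:E2}. This handles the sum in \eqref{eq:main}.

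For the fluid, $n\|w\|_2^2\le2L$, and $\|U-u-\hS[\beta]\|_2\lesssim1/n$ by Lemma \ref{le:path}. It remains to bound $G_t=\sqrt n\,\hS[\beta]$ uniformly in time. By \eqref{eq:Gamma}, $\|\Gamma(\cdot-x)-\Gamma(\cdot-x')\|_2\le C_0|x-x'|^{1/2}$. Under the measure $\QQ$ defined next, $G$ is a normalized sum of independent centered $L^2(\TT)$-valued processes. Hence $\E^\QQ\|G_0\|_2^2\le C_0$ and $\E^\QQ\|G_t-G_s\|_2^4\le C_0|t-s|^2$. By Kolmogorov's criterion, $\sup_t\|G_t\|_2$ is bounded in $\QQ$-probability. By \eqref{eq:contig}, the same holds under $\PP$.
\end{proof}

\subsection{The weighted empirical measure}
Define the weights
\[
\zeta^i_t=\exp\Big(-\frac1\sigma\int_0^tD^i\cdot dW^i-\frac1{2\sigma^2}\int_0^t|D^i|^2ds\Big).
\]
Girsanov's theorem gives, for every set $A$ of indices,
\begin{equation}\label{eq:girsanov}
(\hZ^i)_{i\in A}\text{ are independent copies of }\overline Z\text{ under }\Big(\prod_{i\in A}\zeta^i_T\Big)\PP .
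\end{equation}
Let $\QQ$ be this measure when $A=\{1,\dots,n\}$. Since $h_T\le L$, all positive and negative moments of these products are bounded in terms of $L$ and $\sigma$. In particular,
\begin{equation}\label{eq:contig}
\|\xi\|_{L^p(\PP)}\le C_{p,p',L}\|\xi\|_{L^{p'}(\QQ)},\qquad1\le p<p',
\end{equation}
for every random variable $\xi$. Let $\ell(\zeta)=\zeta-1-\log\zeta$, which is at least $(1-\sqrt\zeta)^2$. For any stopping time $\theta\le T$,
\begin{equation}\label{eq:hellinger}
\E\,\ell(\zeta^i_\theta)=\frac1{2\sigma^2}\E\int_0^\theta|D^i|^2ds .
\end{equation}
Summing over $i$ and interpolating with the moment bounds, we get
\begin{equation}\label{eq:weightsclose}
\sup_{t\le T}\frac1n\sum_i\E|\zeta^i_t-1|^p=o(1),\qquad 1\le p<\infty .
\end{equation}

\begin{proof}[Proof of Proposition \ref{pr:fluct}]
The second claim follows from Lemma \ref{le:regular} and \eqref{eq:contig}.

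For the first, fix $t$ and omit it from the notation. Let $k$ be one of the kernels $k_\phi$, or the kernel $\beta(t,z')-\int F$. It is centered in $z'$. By \eqref{eq:Gamma} and Lemma \ref{le:density}, $\int|k(x,z')|^{5/2}f_t(z')dz'\le C_0$ for all $x$. To treat all terms of $\cS$ together, add an index $i=0$, for which $\hX^0$ is an arbitrary deterministic point and $\zeta^0=1$. Given $i\in\{0,\dots,n\}$, put
\[
\xi_j=k(\hX^i,\hZ^j),\qquad R_i=\frac1n\Big|\sum_j\xi_j\Big|^2,
\]
where $j$ ranges over $\{1,\dots,n\}\setminus\{i\}$. Under $\QQ$, the $\xi_j$ are independent and centered given $\hX^i$. By the Marcinkiewicz--Zygmund inequality, $R_i$ and $|\xi_j|^2$ are bounded in $L^{5/4}(\QQ)$. They are then bounded in $L^{6/5}(\PP)$, by a constant depending on $L$.

We first treat the weighted sum. By \eqref{eq:girsanov}, $\E[\zeta^i\zeta^j\zeta^{j'}\xi_j\cdot\xi_{j'}]=0$ for $j\ne j'$, and $\E[\zeta^i\zeta^j|\xi_j|^2]\le C_0$. Using H\"older's inequality and \eqref{eq:weightsclose} to remove one factor $\zeta^j$, we find
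\begin{equation}\label{eq:weighted}
\E\Big[\frac{\zeta^i}n\Big|\sum_j\zeta^j\xi_j\Big|^2\Big]=\frac1n\sum_j\E\big[\zeta^i(\zeta^j)^2|\xi_j|^2\big]\le C_0+o(1).
\end{equation}

Next we remove the weights. By Cauchy--Schwarz,
\[
\frac1n\Big|\sum_j(1-\zeta^j)\xi_j\Big|^2\le\mathsf B_i\sum_j\ell(\zeta^j),\qquad\mathsf B_i:=\frac1n\sum_j\big(4+2|\zeta^j-1|\big)|\xi_j|^2 .
\]
The part of $\mathsf B_i$ containing $|\zeta^j-1|$ tends to zero in $L^1(\PP)$, by \eqref{eq:weightsclose}. To the other part we apply the weak law of large numbers under $\QQ$, and then \eqref{eq:contig}. This gives $\PP(\mathsf B_i>C_0)=o(1)$, uniformly in $t$, $i$ and $\hX^0$.

On the event $\{\mathsf B_i\le C_0,\ \zeta^i\ge1/2\}$ we use \eqref{eq:weighted} and \eqref{eq:hellinger}. On its complement we use the $L^{6/5}$ bound. The result is
\[
\E R_i\le C_0(1+\E h_t)+o(1)+C_L\PP(\zeta^i<1/2)^{1/6}.
\]
For $i=0$ the last term vanishes, and we integrate over $\hX^0\in\TT$. The average of the last term over $i\ge1$ is $o(1)$, by \eqref{eq:weightsclose}. Since $\sum_i|\hS^i|^2=\frac1n\sum_{i\ge1}R_i$ when $k=k_\beta$, the proof is complete.
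\end{proof}

\subsection{Pathwise bounds}
Let $B^i=B(X^i,2Ka)$, and let $q(x)=\max_ja/(a+|x-\hX^j|)$. For fixed $p>3$ we have $\int q^p\le C_pna^3\le C_pn^{-2}$. Define
\[
d^i_t=n\int_{B^i_0}|u^n_0-u_0|^2+\int_0^{t\wedge\tau_i\wedge\tau}\fint_{B^i_s}\big(|w|^2+\rr^2\big)\,ds .
\]

\begin{lemma}\label{le:path}
The following hold for a.e.\ $t<\tau$.
\begin{enumerate}[(a)]
\item We have $|S|+|\Xi|+a|\nabla S|+a|\nabla\Xi|\lesssim1$, and so $\|\Xi\|_2\lesssim1/n$. Within $10Ka$ of a marked center, the same sum is at most $C$. For all $g\in H^1(\TT)$,
\begin{equation}\label{eq:trace}
\sum_{i\in I}\fint_{B^i}|g|^2\le C_0n\big(K^{-1}\|\nabla g\|_2^2+\|g\|_2^2\big).
\end{equation}
\item For $i\in I$, we have $|Z^i-\hZ^i|\lesssim1/n$ and $n|X^i-\hX^i|\le C((\Theta^i)^2+d^i)$.
\item For $\phi\in\Phi$, we have $\|S[\phi]-\hS[\phi]\|_2\lesssim1/n$. There is a process $\epsilon_t\ge0$ with $\int_0^\tau\epsilon_tdt\lesssim n^{-1/4}$ such that
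\[
\sum_{i\in I}\sup_{B^i}\big(|m^i|+a|\nabla m^i|\big)^2\le2\cS_t+\epsilon_t .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We argue up to the first time that $|X^i-\hX^i|=n^{-3/4}$ for some free $i$. Part (b) and continuity then show that this time is not reached before $\tau$. Until that time, (R1) and \eqref{eq:potential} hold, with other constants, for the true centers of the free particles.

(a) The pointwise bounds follow from \eqref{eq:potential}, \eqref{eq:Gamma} and \eqref{eq:cutoffbound}. Near a marked center we use that all free centers are at distance at least $\rho_1/2$.

Let $\mu$ be $1/n$ times the sum of the uniform probability measures on the $B^i$, $i\in I$. Let $G_K$ be the Green function of $K-\Delta$ on $\TT$, so that $0<G_K(y)\le C_0|y|^{-1}e^{-\sqrt K|y|/2}$. We claim that $G_K*\mu(x)\le C_0/K$ for every $x$. By (R2), at most two free centers are within $n^{-2/3}/2$ of $x$, and each contributes at most $C_0/(nKa)$. The other centers within $r_0$ contribute $\lesssim n^{-1/3}$ in total. Summing (R1) over dyadic shells bounds the remaining contribution by $C_0/K$. This proves the claim. By Schur's test, the kernel $G_K$ has norm at most $C_0/K$ on $L^2(\mu)$. By duality, $\int|g|^2d\mu\le C_0K^{-1}(\|\nabla g\|_2^2+K\|g\|_2^2)$, which is \eqref{eq:trace}.

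Combining \eqref{eq:trace} with \eqref{eq:majorant}, we obtain
\begin{equation}\label{eq:dsum}
\sum_id^i_t\le\cI_n+C_0\cH_t+C_0\int_0^t\cH_s\,ds .
\end{equation}

(b) Use the columns of $\Psi=\Lambda(\cdot-X^i)$ in \eqref{eq:momentum}. The viscous term and the noise are exactly those of the shadow. Therefore
\begin{equation}\label{eq:impulse}
\Big|\frac{d}{dt}\Big(V^i-\hV^i+n\int\Psi^\top u^n\Big)\Big|\le\frac Cn\kappa_t,\qquad\Big|n\int\Psi^\top u^n\Big|\le\frac C{n^2}\sqrt{\kappa_t},
\end{equation}
where $\kappa_t=\fint_{B^i}(|u^n|^2+\rr^2)$. Here we used $|\nabla\Psi|\le C_0n$ and $|V^i|^2\le C\kappa_t$. Taking $\rr_0=0$, we get
\[
n|V^i_t-\hV^i_t|\le C\Big(\frac{\sqrt{\kappa_0}+\sqrt{\kappa_t}}n+\int_0^t\kappa_s\,ds\Big).
\]
Now $n^{-2}\kappa_0\le C(1+d^i_0)$, and $n^{-2}\kappa_t\lesssim1$ by \eqref{eq:majorant}. Also $\int_0^t\kappa_sds\le2d^i_t+2\int_0^t\sup_{B^i}|U|^2ds\lesssim1$, by \eqref{eq:dsum}. This proves the first bound.

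With that bound in hand, \eqref{eq:potential} gives $(\sup_{B^i}|U|-C_0\Theta^i)_+\lesssim q^i$. By (R3), $\int_0^t(q^i)^2ds\le C_0n^{-1/4}$. Hence $\int_0^t\kappa_sds\le C((\Theta^i_t)^2+d^i_t)$. Integrating the last display in time gives the second bound.

(c) If $|y-y'|\lesssim a$, then $|\Gamma(y)-\Gamma(y')|\lesssim a(a+|y|)^{-2}$. By (b) and \eqref{eq:potential},
\[
|S[\phi]-\hS[\phi]|(x)\lesssim\frac1n+q(x)^2+\sum_{j\notin I}\frac a{a+|x-\hX^j|}.
\]
The sum has at most $L$ terms, so the $L^2$ norm is $\lesssim1/n$. The fields $u$, $\Gamma*F$ and $\Gamma-n\Gamma_0$ are bounded and Lipschitz uniformly in $n$. The same argument therefore gives, on $B^i$,
\[
|m^i-\hS^i|+a|\nabla m^i|\lesssim\frac1n+(q^i)^2+\sum_{j\notin I}\frac a{a+|\hX^i-\hX^j|}.
\]
Square and sum over $i\in I$, using \eqref{eq:potential} at $x=\hX^j$. The result is $\lesssim n^{-1}+\mathsf q+\sqrt{\mathsf q}$, where $\mathsf q=\sum_i(q^i)^4$. We conclude by (R3).
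\end{proof}

By (b) and \eqref{eq:majorant}, all true speeds are $\lesssim1$ before $\tau$. The bounds on positions in (b) extend by continuity to every $t\le\tau_i\wedge\tau$.

\subsection{Relative energy}

\begin{proof}[Proof of Proposition \ref{pr:energy}]
\textbf{Step 1.} We first bound the drifts. Let $i$ be free. On the support of $\eta(\cdot-X^i)$ we have $\Xi=0$. Lemma \ref{le:drag} and \eqref{eq:mismatch} give
\[
A^i=\int\eta^\top(\cdot-X^i)\,u^n-V^i,\qquad D^i=\int\eta^\top(\cdot-X^i)(w+m^i)-w^i .
\]
By Lemma \ref{le:path},
\begin{equation}\label{eq:Dbound}
\mathsf d^2:=\sum_{i\in I}|D^i|^2\le C_0\big(nK^{-1}\|\nabla w\|_2^2+n\|w\|_2^2+\cS_t+\epsilon_t+1\big).
\end{equation}
Together with \eqref{eq:majorant} and Proposition \ref{pr:fluct}, this proves \eqref{eq:E1}.

If $i$ is marked, let $N$ be the $10Ka$-neighborhood of the two centers of its pair. Cauchy--Schwarz and Lemma \ref{le:path}(a) give $|A^i|^2\le Cn\int_N|\nabla u^n|^2\le C+Cn\int_N|\nabla w|^2$. Hence $\int_0^{t\wedge\tau}\sum_{i\notin I}|A^i|^2ds\le C(J_t+\cH_t)$. Also
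\[
\Theta^i_{t\wedge\tau}\le\Theta^i_{\tau_i}+\int_{\tau_i}^{t\wedge\tau}|A^i|ds+\sigma\sup_{\tau_i\le s\le T}|W^i_s-W^i_{\tau_i}|,
\]
and the last term has bounded second moment given $\F_{\tau_i}$. Since $|D^i|\le|A^i|+C_0\Theta^i$, we obtain \eqref{eq:E2}.

\textbf{Step 2.} We compute $d\cH$ between marking times. There $U$ is an affine function of $(\hV^j)_{j\in I}$. Its coefficients are adapted, and they are test fields in the sense of Remark \ref{re:test}. So we may apply It\^o's product rule together with \eqref{eq:momentum}. Denote the drift of $U$ by $\dot U$.

The coefficient $U_{jk}$ of the $k$-th component of $\hV^j$ is $\frac1n\Gamma(\cdot-X^j)e_k$ plus a uniformly bounded field supported in $\cN$. Thus $\|U_{jk}\|_2\le C/n$. The second order terms in $d\cH$, including the one in $\overline{\mathcal K}$, add up to
\[
\tfrac32\sigma^2n-3\sigma^2|I|+\tfrac32\sigma^2|I|+\tfrac12\sigma^2n\sum_{j,k}\|U_{jk}\|_2^2\le C(1+J).
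\]
Since $\int(u^n\cdot\nabla U)\cdot U=0$, the drift of $\cH$ is at most
\begin{equation}\label{eq:drift}
-\frac n2\big(\|\nabla w\|_2^2+\|\nabla\rr\|_2^2\big)+n\int(|w|^2+\rr^2)|\nabla U|+n|\mathsf E|+C(1+J),
\end{equation}
where
\[
\mathsf E=\int(\dot U+U\cdot\nabla U)\cdot w+\int\nabla U:\nabla w+\frac1n\sum_{i\in I}w^i\cdot(D^i-b^i).
\]
By \eqref{eq:potential}, $(|\nabla U|-C_0)_+\lesssim n(q^2+1_\cN)$. The $L^{7/4}$ norm of the right side is $\lesssim n^{-1/7}$. By H\"older's and Sobolev's inequalities,
\begin{equation}\label{eq:convective}
n\int(|w|^2+\rr^2)|\nabla U|\le C\cH+o(1)\,n\big(\|\nabla w\|_2^2+\|\nabla\rr\|_2^2\big).
\end{equation}

\textbf{Step 3.} We estimate $\mathsf E$. Let $S_0=\frac1n\sum_{j\in I}b^j-\int F$. The equation for $\Gamma$ gives
\[
\int\nabla S:\nabla w=\frac1n\sum_{j\in I}b^j\cdot w^j-\int(\varsigma*F)\cdot w-S_0\cdot\int w .
\]
The first term cancels the drag term in $\mathsf E$. Using also the equation for $u$, we find
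\begin{align*}
\mathsf E={}&\int(F-\varsigma*F-S_0)\cdot w+\int\big(\nabla\Xi-U\otimes U+u\otimes u\big):\nabla w\\
&+\int(\dot S+\dot\Xi)\cdot w+\frac1n\sum_{i\in I}w^i\cdot D^i .
\end{align*}
We bound these terms with Lemma \ref{le:path}.
\begin{itemize}
\item We have $|\int(F-\varsigma*F)\cdot w|\le Ca\|\nabla w\|_2$ and $n|S_0|^2\le2\cS+1$.
\item By \eqref{eq:cutoffbound}, $n\|\nabla\Xi\|_2^2\le C(\cS+\epsilon+J)$.
\item By \eqref{eq:potential}, $(|S|-C_0)_+\lesssim q$. Hence $n\|S\|_4^4\le C_0n\|S\|_2^2+o(1)$. Since $\|\Xi\|_2^2+\|\Xi\|_4^4\lesssim n^{-2}$, we get $n\|U\otimes U-u\otimes u\|_2^2\le C(\cS+1)$.
\item The drift of $b^j$ is $\beta'(t,\hZ^j)+D^j$, and $\partial_tF=-\sum_k\partial_k\int v_k\beta f\,dv+\int\beta'f\,dv$. Therefore
\[
\dot S=S[\beta']-\sum_k\partial_k\Big(S[v_k\beta]+\frac1n\sum_{j\in I}w^j_k\,\Gamma(\cdot-X^j)b^j\Big)+\frac1n\sum_{j\in I}\Gamma(\cdot-X^j)D^j .
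\]
The last term has $L^2$ norm at most $C_0n^{-1/2}\mathsf d$. As $|w^j|\lesssim1/n$, the rest has squared $H^{-1}$ norm at most $C(\cS+1)/n$.
\item Differentiating \eqref{eq:cutoff} in time and using \eqref{eq:potential} gives the crude bound $|\dot\Xi|\lesssim(n+\mathsf d)1_\cN$. Thus $\|\dot\Xi\|_{6/5}\lesssim n^{-2/3}+n^{-5/3}\mathsf d$, and we pair this with $\|w\|_6$.
\item Lastly, $\sum_{i\in I}|w^i||D^i|\lesssim n^{-1/2}\mathsf d$.
\end{itemize}
Altogether,
\[
n|\mathsf E|\le C\sqrt n\|w\|_{H^1}(1+\cS+\epsilon+J)^{1/2}+\Big(C\sqrt n\|w\|_2+o(1)\big(1+\sqrt n\|w\|_{H^1}\big)\Big)\mathsf d .
\]
By Young's inequality and \eqref{eq:Dbound}, this is at most $\frac n4\|\nabla w\|_2^2+C(1+\cH+\cS+\epsilon+J)$. In view of \eqref{eq:drift} and \eqref{eq:convective}, the drift of $\cH$ is at most $C(1+\cH+\cS+\epsilon+J)$.

\textbf{Step 4.} It remains to treat the jumps and the initial value. Suppose some particles are marked at a time $\theta\le\tau$ with $\theta<\tau_*$. Let $U^-$ and $U^+$ be the comparison fields built from the old and the new set of marked pairs. Both are admissible just before $\theta$. The jump of $\cH$ is therefore the limit, as $t\uparrow\theta$ outside a null set, of
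\[
\frac n2\big(\|u^n-U^+\|_2^2-\|u^n-U^-\|_2^2\big)+\frac12\sum_{i:\,\tau_i=\theta}\big(|V^i|^2-|w^i|^2\big).
\]
We have $\|U^+-U^-\|_2\lesssim1/n$ and $\|u^n-U^-\|_2\lesssim n^{-1/2}$, so the first term is $o(1)$. By Lemma \ref{le:path}(b), the second is at most half the jump of $J$. Hence the jump of $\cH$ is at most that of $J$.

On $\Omega'$ we have $\cH_0\le C_0(1+\cI_n+\cS_0)$. Since $\cH\ge0$, localization and Fatou's lemma give
\[
\E\cH_t\le C+\E J_t+C\int_0^t\E[\cH_s+\cS_s+J_s]\,ds .
\]
Proposition \ref{pr:fluct} now yields \eqref{eq:E3}. Finally, $y$ is bounded because $\cH\le\cH_0+2L$, $h\le L$ and $J\le\sum_i(\Theta^i_T)^2$.
\end{proof}

\subsection{Counting encounters}

\begin{proof}[Proof of Proposition \ref{pr:encounters}]
Suppose $\tau_i\le t\wedge\tau$, and let $j$ be the partner of $i$. Then $\tau_j=\tau_i$, since otherwise $\tau^{\rm rep}<\tau_i$. The particles which have $j$ as partner are at distance $10Ka$ from $j$ and at least that far from each other. So there are at most $C_0$ of them.

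Let $c$ be as in Lemma \ref{le:density}, and put $\Sigma=(\Theta^i)^2+(\Theta^j)^2$. By Lemma \ref{le:path}(b), at time $\tau_i$ we have $n|\hX^i-\hX^j|\le C_1(\Sigma+d^i+d^j)$, with $C_1$ independent of $n$ and $L$. Let $0<\delta\le c/C_1$. Apply the inequality $r\le s+e^{r-s}$ with $r=c\Sigma$ and $s=-\log(\zeta^i\zeta^j)-2+\delta C_1(d^i+d^j)$. At time $\tau_i$, this gives
\begin{equation}\label{eq:pairbound}
c\Sigma\le\ell(\zeta^i)+\ell(\zeta^j)+\delta C_1(d^i+d^j)+e^2\zeta^i\zeta^je^{2c\Sigma}g(\hX^i-\hX^j),\qquad g(y):=e^{-\delta n|y|}.
\end{equation}

Consider the last term for a fixed pair $i\ne j$. By optional stopping and \eqref{eq:girsanov}, its expectation is at most $e^2\E^\QQ[e^{2c\Sigma_T}\sup_sg(\hX^i_s-\hX^j_s)]$. Moreover,
\[
\sup_sg(\hX^i_s-\hX^j_s)\le g(\hX^i_0-\hX^j_0)+\delta n(\Theta^i_T+\Theta^j_T)\int_0^Tg(\hX^i_s-\hX^j_s)\,ds .
\]
Since $\|g\|_1\le C_0(\delta n)^{-3}$, Lemma \ref{le:density} bounds the expectation by $C_\delta n^{-2}$.

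Now sum \eqref{eq:pairbound} over the marked particles $i$, extending the sum in the last term to all pairs. By \eqref{eq:hellinger} with $\theta=\tau_i\wedge\tau\wedge t$, and by \eqref{eq:dsum},
\[
\E J_t\le C_0\E h^\circ_t+C_0C_1\delta\Big(1+\E\cH_t+\int_0^t\E\cH_s\,ds\Big)+C_\delta .
\]
It remains to choose $\delta$ with $C_0C_1\delta\le1/4$.
\end{proof}

\section{Excluding repeated encounters}\label{se:repeat}

\begin{proof}[Proof of Proposition \ref{pr:repeat}]
By \eqref{eq:contig}, we may work under $\QQ$. By Lemma \ref{le:regular}, we may restrict to the event that the shadows are regular up to time $T$ and have speeds at most $\log n$.

\textbf{Step 1.} We locate the marked particles in terms of the shadows. The bounds \eqref{eq:impulse} also hold for a released particle. They hold for a bound pair with $\Psi=\Psi^{ij}$, with $V^i+V^j-\hV^i-\hV^j$ in place of $V^i-\hV^i$, and with $\kappa$ averaged over the $8a$-neighborhood of the two centers. In both cases, Lemma \ref{le:path}(a), Sobolev's inequality and \eqref{eq:majorant} give
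\[
\kappa_t\lesssim n^2,\qquad\kappa_t\le C\big(1+n\|w\|_{H^1}^2+n\|\rr\|_{H^1}^2\big).
\]
So both error terms in \eqref{eq:impulse} contribute $\lesssim1/n$ up to time $\tau$.

Call the eight solutions $x\in\TT$ of $2x=\hX^i_t+\hX^j_t$ the \emph{midpoints} of $\{i,j\}$. Up to time $\tau$, we have shown the following.
\begin{itemize}
\item The center of mass of a bound pair is at distance $\lesssim1/n$ from one of its midpoints. Both members are thus within $\rho$ of that midpoint.
\item A particle $i$ released at time $\theta$ stays at distance $\lesssim1/n$ from a path
\[
R^i_t=\hX^i_t+\xi+(t-\theta)\xi',\qquad t\ge\theta,
\]
where $\xi,\xi'$ are $\F_\theta$-measurable and $|\xi'|\lesssim1$. Here $\xi'$ is the value at $\theta$ of the function differentiated in \eqref{eq:impulse}.
\end{itemize}

\textbf{Step 2.} Call $\{i,j\}$ a \emph{candidate} if its shadows come within $n^{-0.999}$ of each other during $[0,T]$. Every pair of free particles which is marked by time $\tau$ is a candidate. We claim that, with probability $1-o(1)$:
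\begin{enumerate}[(i)]
\item there are at most $n^{0.01}$ candidates;
\item no midpoint of a candidate ever comes within $3\rho$ of a third shadow;
\item midpoints of two disjoint candidates never come within $n^{-0.01}$ of each other.
\end{enumerate}
For fixed indices, each of the events involved concerns at most four shadows. Replace $u$ by $0$ for these shadows, and $f_0$ by a spatially uniform Maxwellian. By Girsanov's theorem and H\"older's inequality, the original probability is at most $C_p$ times the new one to the power $1/p$, for any $p>1$.

Under the new law, the initial positions are independent and uniform given the velocity paths. The $r$-neighborhood of a path of length $\lesssim1$ has volume $\lesssim r^2$. We integrate successively over $\hX^i_0-\hX^j_0$, over the corresponding difference for the second pair in (iii), and over the remaining relative position. After summing over indices, the expected number of candidates is at most $n^{2-1.998+o(1)}$. Property (ii) fails with probability at most $n^{3-1.998-1.02+o(1)}$, and (iii) with probability at most $n^{4-3.996-0.02+o(1)}$. The claim follows.

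\textbf{Step 3.} Let $s_1=n^{-0.52}$ and $s_2=n^{-0.02}$. We claim that, with probability $1-o(1)$, every particle $i$ released at a time $\theta<\tau$ satisfies:
\begin{enumerate}
\item[(iv)] after time $\theta+s_1$, the path $R^i$ never comes within $2\rho_1$ of a shadow $\hX^k$ with $k\ne i$, or of the path $R^k$ of another particle released by time $\theta$;
\item[(v)] after time $\theta+s_2$, the path $R^i$ never comes within $3\rho$ of a midpoint of a candidate not containing $i$.
\end{enumerate}
At most $L$ particles are released before $\tau$. We list them in order of release and treat them one at a time. Then $\theta$ is a stopping time, and the index $i$ is $\F_\theta$-measurable. Condition on $\F_\theta$ and on the entire paths of all other shadows. This fixes all the targets in (iv) and (v). Under $\QQ$, the process $\hZ^i$ still solves \eqref{eq:limitSDE} after $\theta$, with an independent Brownian motion. By Girsanov's theorem and Cauchy--Schwarz, it suffices to treat the case in which $u$ is replaced by $0$ in this one equation.

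In that case $R^i_{\theta+s}$ is a periodized isotropic Gaussian, with variance comparable to $s^3$. By (R1), any ball of radius $r$ contains $\lesssim1+nr^3$ of the targets in (iv). So the probability that $R^i_{\theta+s}$ is within $4\rho_1$ of one of them is $\lesssim\rho_1^3(s^{-9/2}+n)$. All speeds are $\lesssim1$. A violation of (iv) therefore forces $R^i$ to spend a time $\gtrsim\rho_1$ within $4\rho_1$ of a target, after time $\theta+s_1/2$. By Markov's inequality, its probability is
\[
\lesssim\rho_1^2\int_{s_1/2}^T(s^{-9/2}+n)\,ds\lesssim n^{-1.98}(n^{1.82}+n).
\]
In the same way, given (i), the probability that (v) fails is $\lesssim n^{0.01}\rho^2s_2^{-7/2}=n^{-0.94}$.

\textbf{Step 4.} Assume (i)--(v), and consider times up to $\tau$. By (ii), no third free particle is near a pair at the moment it is marked. By (ii) and (iii), a bound particle stays at distance at least $\rho$ from all free particles and from all other bound pairs.

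A released particle also stays at distance at least $\rho$ from all bound pairs. After time $\theta+s_2$ this follows from (v). Before that time the particle is at distance $\lesssim s_2$ from a midpoint of its own pair, and (iii) applies.

Consequently, at the moment of its release, a particle is at distance at least $\rho$ from all the others. Since speeds are $\lesssim1$ and $s_1=n^{-0.01}\rho$, it remains at distance at least $\rho/2$ until $\theta+s_1$. From then on, (iv) keeps it more than $\rho_1$ away from the free particles and from those released no later than itself. For two released particles, apply this to the one released last. No marked particle can thus trigger $\tau^{\rm rep}$ by time $\tau$.
\end{proof}

\appendix
\section{Existence of weak solutions}\label{ap:existence}

\begin{proof}[Proof of Proposition \ref{pr:existence}]
We combine Leray's regularization with a penalization of the rigidity constraint, in the spirit of \cite{BCM}. Fix $n$ and work on $\Omega_n$, setting all unknowns to zero elsewhere. Let $j_\varepsilon$ be a mollifier. Let $\vartheta\ge0$ be smooth and positive exactly on $\{|y|<a\}$. In this proof, $u$ denotes the microscopic velocity. Put
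\[
g^i=u-V^i-\omega^i\times(x-X^i),\qquad\lambda^i=\varepsilon^{-1}\vartheta(x-X^i)g^i,
\]
and consider, on the whole torus,
\begin{gather*}
\partial_tu+(j_\varepsilon*u)\cdot\nabla u-\Delta u+\nabla p=-\sum_i\lambda^i,\qquad\dv u=0,\qquad dX^i=V^idt,\\
\frac1ndV^i=\Big(\int\lambda^i\Big)dt+\frac\sigma ndW^i,\qquad\frac{2a^2}{5n}\frac{d\omega^i}{dt}=\int(x-X^i)\times\lambda^i .
\end{gather*}
The noise is additive, and the nonlinearity is locally Lipschitz from $L^2$ to $H^{-1}$. So there is a unique local adapted solution. It\^o's formula gives
\begin{equation}\label{eq:approxenergy}
\mathcal K^\varepsilon_t+\int_0^t\Big(\|\nabla u^\varepsilon\|_2^2+\frac1\varepsilon\sum_i\int\vartheta(x-X^{i,\varepsilon})|g^{i,\varepsilon}|^2\Big)ds=\mathcal K_0+\frac32\sigma^2t+M^\varepsilon_t,
\end{equation}
where $M^\varepsilon=\frac\sigma n\sum_i\int V^{i,\varepsilon}\cdot dW^i$. Hence the solution is global. Moreover, the supremum in $t$ of the left side is bounded in $L^1(\PP)$, and $M^\varepsilon_T$ is bounded in $L^2(\PP)$, uniformly in $\varepsilon$.

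By these bounds and the Skorokhod--Jakubowski theorem \cite{Jakubowski}, we may assume that, along a subsequence and on a new probability space, the following hold almost surely.
\begin{itemize}
\item The initial data converge strongly, and $X^\varepsilon,W^\varepsilon,M^\varepsilon$ converge uniformly.
\item We have $u^\varepsilon\rightharpoonup u$ in $L^2(0,T;H^1)$ and $(V^\varepsilon,\omega^\varepsilon)\rightharpoonup(V,\omega)$ in $L^2(0,T)$.
\item The products $u^\varepsilon\otimes u^\varepsilon$ converge weakly in $L^{5/3}([0,T]\times\TT)$, say to $u\otimes u+\cR$.
\end{itemize}
Then $\cR$ is the weak limit of $(u^\varepsilon-u)\otimes(u^\varepsilon-u)$, so it is nonnegative. Set $\rr=(\operatorname{tr}\cR)^{1/2}$. The functional $\varrho\mapsto\iint|\nabla\sqrt\varrho|^2$ is convex and lower semicontinuous, and therefore
\[
\int_0^t\big(\|\nabla u\|_2^2+\|\nabla\rr\|_2^2\big)ds\le\liminf_{\varepsilon\to0}\int_0^t\|\nabla u^\varepsilon\|_2^2\,ds .
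\]
Integrating \eqref{eq:approxenergy} against nonnegative functions of $t$ now gives \eqref{eq:energy}. The penalty term forces $u$ to be rigid on each ball.

A test field for the limiting paths is constant on the approximate balls when $\varepsilon$ is small. For such a field, the terms $\lambda^i$ cancel between the fluid and particle equations. Since $\|j_\varepsilon*u^\varepsilon-u^\varepsilon\|_2\le\varepsilon\|\nabla u^\varepsilon\|_2$, we obtain \eqref{eq:momentum} in the limit, with its initial condition.

Finally, take the usual augmentation of the filtration generated by the initial data and the restrictions of the limits to $[0,t]$. Independence of the increments of $W$ from the past passes to the limit. So does the martingale property of $M$, by uniform integrability. Averaging over $[t-\delta,t]$ and letting $\delta\to0$ gives progressively measurable versions.
\end{proof}

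\begin{thebibliography}{99}
\bibitem{Allaire} G. Allaire, \emph{Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes I}, Arch. Rational Mech. Anal. \textbf{113} (1991).
\bibitem{BDGR} E. Bernard, L. Desvillettes, F. Golse and V. Ricci, \emph{A derivation of the Vlasov--Navier--Stokes model for aerosol flows from kinetic theory}, Commun. Math. Sci. \textbf{15} (2017).
\bibitem{BCM} C. Bost, G.-H. Cottet and E. Maitre, \emph{Convergence analysis of a penalization method for the three-dimensional motion of a rigid body in an incompressible viscous fluid}, SIAM J. Numer. Anal. \textbf{48} (2010).
\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions}, arXiv:2402.04695.
\bibitem{CH} K. Carrapatoso and M. Hillairet, \emph{On the derivation of a Stokes--Brinkman problem from Stokes equations around a random array of moving spheres}, Comm. Math. Phys. \textbf{373} (2020).
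\bibitem{DGR} L. Desvillettes, F. Golse and V. Ricci, \emph{The mean-field limit for solid particles in a Navier--Stokes flow}, J. Stat. Phys. \textbf{131} (2008).
\bibitem{DJ} M. Duerinckx and P.-E. Jabin, \emph{A duality method for mean-field limits with singular interactions: The 2D Vlasov--Poisson equation and fluctuations}, arXiv:2608.04104.
\bibitem{Feireisl} E. Feireisl, \emph{On the motion of rigid bodies in a viscous incompressible fluid}, J. Evol. Equ. \textbf{3} (2003).
\bibitem{FRZ} E. Feireisl, A. Roy and A. Zarnescu, \emph{On the motion of a large number of small rigid bodies in a viscous incompressible fluid}, J. Math. Pures Appl. \textbf{175} (2023).
\bibitem{FW} X. Feng and Z. Wang, \emph{Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations}, arXiv:2609.08640.
\bibitem{FLR} F. Flandoli, M. Leocata and C. Ricci, \emph{The Navier--Stokes--Vlasov--Fokker--Planck system as a scaling limit of particles in a fluid}, J. Math. Fluid Mech. \textbf{23} (2021).
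\bibitem{GHMZ} T. Goudon, L. He, A. Moussa and P. Zhang, \emph{The Navier--Stokes--Vlasov--Fokker--Planck system near equilibrium}, SIAM J. Math. Anal. \textbf{42} (2010).
\bibitem{HJ} R. M. H\"ofer and J. Jansen, \emph{Convergence rates and fluctuations for the Stokes--Brinkman equations as homogenization limit in perforated domains}, Arch. Ration. Mech. Anal. \textbf{248} (2024).
\bibitem{HMS} R. M. H\"ofer, A. Mecherbet and R. Schubert, \emph{Derivation of the monokinetic Vlasov--Stokes equations}, preprint, 2025.
\bibitem{HS} R. M. H\"ofer and R. Schubert, \emph{Sedimentation of particles with very small inertia II: Derivation, Cauchy problem and hydrodynamic limit of the Vlasov--Stokes equation}, preprint, 2023.
\bibitem{JTT} J.-F. Jabir, D. Talay and M. Toma\v sevi\'c, \emph{Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing}, arXiv:1712.07490.
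\bibitem{Jakubowski} A. Jakubowski, \emph{The almost sure Skorokhod representation for subsequences in nonmetric spaces}, Theory Probab. Appl. \textbf{42} (1998).
\bibitem{JW} N. Jiang and J. Wu, \emph{Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems}, arXiv:2609.23709.
\bibitem{Lacker} D. Lacker, \emph{On the convergence of closed-loop Nash equilibria to the mean field game limit}, Ann. Appl. Probab. \textbf{30} (2020).
\bibitem{LL} D. Lacker and L. Le Flem, \emph{Closed-loop convergence for mean field games with common noise}, Ann. Appl. Probab. \textbf{33} (2023).
\bibitem{NN} P. T. Nam and T. T. Nguyen, \emph{Propagation of chaos with singular potentials: A weighted duality approach}, arXiv:2611.25687.
\bibitem{Tom} M. Toma\v sevi\'c, \emph{Propagation of chaos for stochastic particle systems with singular mean-field interaction of $L^q$--$L^p$ type}, arXiv:2307.09024.
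\end{thebibliography}

\end{document}
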